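\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\JJ}{\mathsf J}
\newcommand{\AAA}{\mathsf A}
\newcommand{\Ass}{\mathsf{As}}
\newcommand{\calI}{\mathcal I}
\newcommand{\calG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bz}{\mathbf z}
\newcommand{\red}{\mathsf{red}}
\newcommand{\op}{\mathrm{op}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\title{Free Jordan algebras are reversible up to polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The free Jordan algebra on $D$ generators maps to the $\ZZ_2$-invariants of the free associative algebra, where $\ZZ_2$ reverses words. For $D\geq 4$ this map is neither injective nor surjective. We show that, in characteristic zero, its kernel and cokernel have polynomial growth. In particular, the component of degree $n$ of the free Jordan algebra has dimension $\frac12(D^n+D^{\lceil n/2\rceil})+O(n^c)$. This follows from a structure theorem: the free Jordan algebra on finitely many generators is a subdirect product of the free special Jordan algebra and a PI-algebra. As further applications, we prove that the special identities in any fixed number of variables are finitely based, and that the nil radical of a finitely generated free Jordan algebra is nilpotent.
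\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The free Jordan algebra $J$ on $D$ generators has a natural map $\pi$ to the free associative algebra $A$ on the same generators. The image lies in the space $H$ of elements fixed by the reversal of words. By theorems of Shirshov (\cite{Shirshov}) and Cohn (\cite{Cohn}), $\pi$ identifies $J$ with the positive part of $H$ for $D=2$. Cohn also showed that the image is smaller for $D\geq4$. Albert and Paige (\cite{AP}) found that $\pi$ has a kernel $S$ for $D\geq 3$, and Glennie (\cite{Glennie}) wrote down its first elements, the \emph{special identities}. Since then two problems have remained open for $D\geq3$: to find the size of $J$, and to decide whether the special identities follow from finitely many of them. Kashuba and Mathieu (\cite{KM}) proposed a formula for the graded dimensions of $J$, which was disproved by Dotsenko and Hentzel (\cite{DH}). We know of no earlier determination even of the exponential growth rate of $J$.

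The strongest structural information comes from Zelmanov's classification of prime Jordan algebras (\cite{Zelmanov,MZ}). It implies that a special identity which also holds in the Albert algebra lies in the radical of $J$. However, the classification does not see this radical, which is nonzero for large $D$ by a theorem of Medvedev (\cite{Medvedev_nil}). It therefore gives no bound on the size of $S$.

In this paper we control all of $S$, radical included. For every $D$, over a field of characteristic zero, we prove the following.
\begin{itemize}
\item (Theorem~\ref{thm::main}) There is an ideal $I\subset J$ such that $I\cap S=0$ and $J/I$ is a PI-algebra.
\item (Corollary~\ref{cor::growth}) The kernel and the cokernel of $\pi\colon J\to H$ have polynomial growth, so that
\[
\dim J_n=\tfrac12\bigl(D^n+D^{\lceil n/2\rceil}\bigr)+O(n^c),\qquad c=c(D).
\]
\item (Corollary~\ref{cor::basis}) The special identities in $D$ variables are finitely based.
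\item (Corollary~\ref{cor::radical}) The nil radical of $J$ is nilpotent.
\end{itemize}

Our viewpoint of $\ZZ_2$-invariants follows the work of Khoroshkin and Willwacher (\cite{KW}) on the real moduli spaces $\overline{\mathcal M}_{0,n+1}(\mathbb R)$. They recognize the Koszul dual of the operad of chains on these spaces as the $\ZZ_2$-invariants of the associative operad $\Ass$ under the signed reversal. They then obtain a finite presentation of the invariants from the filtration by commutators, and point out that the hardest relation only has to exist. We consider the unsigned reversal, with Jordan elements in place of Lie elements. The corresponding filtration gives a presentation of $A$ of bounded length. The comparison of $J$ with $H$ is thereby reduced to finitely many identities, none of which has to be computed.

The additional ingredient is a way to dispose of any finite list of special identities (Proposition~\ref{prp::key}). We localize over the eigenvalues of one variable and cut Jordan monomials open at an eigenvalue that occurs at only one place. The surjectivity half of that proposition is a version of Zelmanov's \emph{tetrad eaters} (\cite{Zelmanov,MZ}), and Medvedev's work~\cite{Medvedev_nil} is a forerunner of the injectivity half. Letting a commutative ring act by substitutions is a device familiar from the work of Razmyslov and Zubrilin on PI-algebras.

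\subsection{Structure of the paper}

In \S\ref{sec::free} we fix notation, recall the published results that we need, state the main theorem and derive its corollaries. The bounded presentation of $A$ is obtained in \S\ref{sec::model}. In \S\ref{sec::Peirce} we cut Jordan monomials at an idempotent, and in \S\ref{sec::local} we transfer this to the free algebra, which has no idempotents. The main theorem is proved in \S\ref{sec::proof}. The limits of the result are discussed in \S\ref{sec::around}.

\section{Free Jordan algebras and reversible elements}
\label{sec::free}

\subsection{The $\ZZ_2$-action on the free associative algebra}

The ground field $\kk$ has characteristic zero. Jordan products are written $a\cdot b$, and $L_a$ is the operator of multiplication by $a$. Juxtaposition denotes an associative product. An associative algebra is a Jordan algebra under $a\cdot b=\frac12(ab+ba)$.

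For a set $Y$, let $\JJ\langle Y\rangle$ be the free Jordan algebra without unit and $\AAA\langle Y\rangle$ the free associative algebra with unit. Let $\pi\colon\JJ\langle Y\rangle\to\AAA\langle Y\rangle$ be the Jordan homomorphism which is the identity on $Y$. The anti-automorphism $\tau$ of $\AAA\langle Y\rangle$ that fixes $Y$ reverses words, and it fixes the image of $\pi$. We put
\[
\{w\}:=w+\tau(w).
\]
We fix $D$ and $X=\{x_1,\dots,x_D\}$, and write
\[
J=\JJ\langle X\rangle,\qquad A=\AAA\langle X\rangle,\qquad H=A^{\tau},\qquad S=\ker(\pi\colon J\to A).
\]
These spaces are graded by degree. Counting palindromes gives
\begin{equation}
\label{eq::dimH}
\dim H_n=\tfrac12\bigl(D^n+D^{\lceil n/2\rceil}\bigr).
\end{equation}

\subsection{Special identities and Jordan PI-algebras}

A Jordan polynomial, in any set of variables, is a \emph{special identity} if it is killed by $\pi$. A Jordan algebra is a \emph{PI-algebra} if it satisfies an identity that is not special. A \emph{T-ideal} of $J$ is an ideal stable under all endomorphisms. We use the following known theorems.
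\begin{itemize}
\item[(F1)] (Macdonald~\cite{Macdonald}) There is no nonzero special identity in three variables which has degree at most one in one of them.
\item[(F2)] (Medvedev~\cite{Medvedev_PI}; see~\cite{Shestakov} for special algebras) Let $B$ be a finitely generated Jordan PI-algebra. The associative algebra generated by the operators $L_b$, $b\in B$, satisfies a polynomial identity, and the nil radical of $B$ is nilpotent.
\item[(F3)] (Shirshov, Berele~\cite{Berele}) A finitely generated associative PI-algebra has polynomial growth.
\item[(F4)] (Va\u{\i}s--Zelmanov~\cite{VZ}) The variety generated by a finitely generated Jordan PI-algebra has the Specht property, that is, its subvarieties satisfy the descending chain condition.
\end{itemize}
Only (F1) enters the proof of the main theorem. The others are needed for the corollaries.

\subsection{Overview of results}

\begin{theorem}
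\label{thm::main}
For every $D$ there is a multilinear Jordan polynomial $p$, which is not a special identity, with the following property. Let $I\subset J$ be the ideal generated by all values of $p$ on $J$, and let $\calI\subset A$ be the ideal generated by $\pi(I)$. Then
\[
I\cap S=0\qquad\text{and}\qquad H\cap\calI\subset\pi(J).
\]
In particular $I\cdot S=0$, and $J$ is a subdirect product of the free special Jordan algebra $\pi(J)$ and the PI-algebra $J/I$.
\end{theorem}

Since $p$ is multilinear, $I$ is a graded T-ideal and $\calI$ is graded.

\begin{corollary}
\label{cor::growth}
There is $c=c(D)$ such that $\dim S_n=O(n^c)$ and $\dim H_n/\pi(J_n)=O(n^c)$. Hence both $\dim J_n$ and $\dim\pi(J_n)$ are equal to $\frac12(D^n+D^{\lceil n/2\rceil})+O(n^c)$.
\end{corollary}
\begin{proof}
By the linearized Jordan identity, the multiplication algebra of $J/I$ is generated by the finitely many operators $L_{x_i}$ and $L_{x_i\cdot x_j}$ (\cite[Ch.~II]{Jacobson}). It has polynomial growth by (F2) and (F3). The space $(J/I)_n$ is spanned by words of length less than $n$ in these operators, applied to elements of $X$. Thus $\dim(J/I)_n=O(n^c)$ for some $c\geq0$, and $S_n$ embeds into $(J/I)_n$.

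By Lemma~\ref{lem::span} below, $A=\kk+\sum_w w\,\pi(J)$, where $w$ runs over $2^D$ words. Therefore $\dim(A/\calI)_n=O(n^c)$. The space $H_n/\pi(J_n)$ is a quotient of $H_n/(H_n\cap\calI)\subset(A/\calI)_n$. It remains to apply~\eqref{eq::dimH}.
\end{proof}

\begin{corollary}
\label{cor::basis}
The ideal $S$ is finitely generated as a T-ideal of $J$. Thus there is a finite list of identities which a Jordan algebra with $D$ generators satisfies if and only if it is a homomorphic image of a special Jordan algebra.
\end{corollary}
\begin{proof}
A T-ideal $T\subset J$ is the set of identities in $D$ variables of the algebra $J/T$. So (F4), applied to $J/I$, gives the ascending chain condition for T-ideals containing $I$. Let $S^{(j)}\subset S$ be the T-ideal generated by the components of $S$ of degree at most $j$. The chain $S^{(j)}+I$ stabilizes, so $S\subset S^{(j)}+I$ for some $j$. Then $S=S^{(j)}+(S\cap I)=S^{(j)}$.
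\end{proof}

\begin{corollary}
\label{cor::radical}
The nil radical of $J$ is nilpotent.
\end{corollary}
\begin{proof}
The algebra $A$ is a domain, so the nil radical lies in $S$. It therefore embeds into the nil radical of $J/I$, which is nilpotent by (F2).
\end{proof}

\section{A bounded model of the free associative algebra}
\label{sec::model}

\subsection{The filtration by Jordan factors}

Let $T(J)$ be the tensor algebra of the vector space $J$, and put $T_m=\bigoplus_{0\leq j\leq m}J^{\otimes j}$. The map $\pi$ extends to a homomorphism $T(J)\to A$. It kills the elements
\begin{equation}
\label{eq::relations}
a\otimes b+b\otimes a-2\,a\cdot b,\qquad
\sum_{\text{cyclic}}\bigl((a\cdot b)\otimes c-c\otimes(a\cdot b)\bigr)
\qquad(a,b,c\in J).
\end{equation}
The elements of the first kind already generate the kernel. Indeed, the quotient by them and the algebra $A$ both represent Jordan homomorphisms from $J$ to unital associative algebras.

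Let $R_m\subset T_m$ be spanned by the tensors $u\otimes r\otimes v$, where $r$ is one of the elements~\eqref{eq::relations} and the lengths of $u$ and $v$ satisfy $|u|+|v|\leq m-2$. Then $A$ is the direct limit of the spaces $T_m/R_m$.

Filtering $A$ by the number of Lie factors, as in~\cite{KW}, produces a symmetric algebra. Filtering by the number of Jordan factors produces a quotient of an exterior algebra, so this filtration terminates. The following lemma is classical in substance (compare~\cite{Cohn}).

\begin{lemma}
\label{lem::span}
For $j\geq1$, the space $T_j/(T_{j-1}+R_j)$ is spanned by the tensors $x_{i_1}\otimes\dots\otimes x_{i_{j-1}}\otimes a$ with $i_1<\dots<i_{j-1}$ and $a\in J$. In particular it vanishes for $j\geq D+2$, and $T_{D+1}$ maps onto $A$.
\end{lemma}
\begin{proof}
By the first relation, this space is a quotient of $\bigwedge^jJ$. By the second,
\[
(a\cdot b)\wedge c\equiv a\wedge(b\cdot c)+b\wedge(c\cdot a)
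\]
in any two adjacent places. Induction on the degree of the left factor makes this factor a generator. Apply this to the places $(1,2)$, then to $(2,3)$, and so on.
\end{proof}

\subsection{Relations of bounded length}

The next argument is a simple instance of the diamond lemma (\cite{Bergman}).

\begin{proposition}
\label{prp::model}
For $m=2D+4$, the map $T_m/R_m\to A$ is an isomorphism.
\end{proposition}
\begin{proof}
Put $d=D+2$. By Lemma~\ref{lem::span}, the map is onto, and there is a linear map $\red\colon J^{\otimes d}\to T_{d-1}$ with $u-\red(u)\in R_d$. It suffices to show that $R_{k+1}\cap T_k=R_k$ for $k\geq2d$.

Define $\red_L,\red_R\colon T_{k+1}\to T_k$ as follows. Both are the identity on $T_k$. On $J^{\otimes(k+1)}$ they apply $\red$ to the first, respectively the last, $d$ factors. These two groups of factors are disjoint. Modulo $R_k$, both results are congruent to the one obtained by reducing both groups, so $\red_L\equiv\red_R$.

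Consider $u\otimes r\otimes v$ with $|u|+|v|=k-1\geq2d-1$. One of $u,v$ has length at least $d$, and by symmetry we may assume it is $u$. Let $u'$ be the result of reducing the first $d$ factors of $u$. Write $r=r_2+r_1$ with $r_i\in J^{\otimes i}$. Then
\[
\red_L(u\otimes r\otimes v)=u'\otimes r\otimes v+(u-u')\otimes r_1\otimes v\in R_k.
\]
Hence $\red_L(R_{k+1})\subset R_k$. Since $\red_L$ is the identity on $T_k$, the claim follows.
\end{proof}

\section{Cutting Jordan monomials at an idempotent}
\label{sec::Peirce}

In this section and the next, $\kk$ is algebraically closed unless we say otherwise.

\subsection{Peirce decompositions}

We recall the standard Peirce rules (\cite[Ch.~III]{Jacobson}). Let $B$ be a unital Jordan algebra with orthogonal idempotents $e_c$ that sum to $1$. Then $B$ is the direct sum of the spaces $B_{cd}=B_{dc}$, and $L_{e_{c'}}$ acts on $B_{cd}$ by $\frac12(\delta_{c'c}+\delta_{c'd})$. We call $c,d$ the \emph{labels} of $B_{cd}$. The following hold.
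\begin{itemize}
\item[(P1)] Spaces with disjoint sets of labels have zero product, and $B_{cd}\cdot B_{dc'}\subset B_{cc'}$ for distinct $c,d,c'$.
\item[(P2)] $(a_1\cdot a_2)\cdot a_3=a_1\cdot(a_2\cdot a_3)$ if $a_i\in B_{c_{i-1}c_i}$ and $c_0,\dots,c_3$ are distinct.
\end{itemize}
For a single idempotent $e$, let $B_1,B_{1/2},B_0$ be the eigenspaces of $L_e$. The space $B_1$ is a subalgebra. For $a\in B_1$, let $\rho(a)$ be the operator $2L_a$ on $B_{1/2}$. For $u,u'\in B_{1/2}$, let $h(u,u')$ be the component of $u\cdot u'$ in $B_1$. Then:
\begin{itemize}
\item[(P3)] $2\rho(a\cdot b)=\rho(a)\rho(b)+\rho(b)\rho(a)$.
\item[(P4)] $2\,a\cdot h(u,u')=h(\rho(a)u,u')+h(u,\rho(a)u')$.
\end{itemize}

Let $\Lambda=\kk[s+t,st]$ be the ring of symmetric polynomials in $s,t$. Its maximal ideals are the unordered pairs $\{c,d\}$ of scalars. An element $x$ of a Jordan algebra makes this algebra a $\Lambda$-module, by
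\[
s+t\mapsto 2L_x,\qquad st\mapsto 2L_x^2-L_{x\cdot x}.
\]
These two operators commute by the Jordan identity. In an associative algebra, $s$ and $t$ are the left and right multiplications by $x$. By (F1), in any Jordan algebra and for any polynomial $q$,
\begin{equation}
\label{eq::Lq}
2L_{q(x)}\ \text{ is the action of }\ q(s)+q(t).
\end{equation}

Suppose that $B$ is finite-dimensional. Let $e_c\in\kk[x]$ be the spectral idempotents of $x$, indexed by the roots $c$ of its minimal polynomial. Apply~\eqref{eq::Lq} to the multiples of the minimal polynomial and to the $e_c$. This shows that the generalized eigenspace of $\Lambda$ at the point $\{c,d\}$ is exactly $B_{cd}$, where $B_{cd}=0$ unless $c$ and $d$ are both roots.

\subsection{From Jordan monomials to words}

Fix an idempotent $e$, and elements $y_1,\dots,y_k\in B_1$ and $u,u'\in B_{1/2}$. For a word $v$ in the letters $y_i$, let $\rho(v)$ be the corresponding product of the operators $\rho(y_i)$.

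\begin{lemma}
\label{lem::cut}
\begin{enumerate}
\item If $q(y_0,y_1,\dots,y_k)$ is a multilinear special identity, then $q(h(u,u'),y_1,\dots,y_k)=0$.
\item If $B$ is an associative algebra, then for all words $v,v'$ in the $y_i$,
\[
v\,h(u,u')\,v'+\tau(v')\,h(u,u')\,\tau(v)=h\bigl(\rho(v)u,\rho(\tau v')u'\bigr)+h\bigl(\rho(v)u',\rho(\tau v')u\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $q$ be any Jordan polynomial linear in $y_0$, and write $\pi(q)=\sum\alpha_{v,v'}\,v\,y_0\,v'$. We claim that
\[
q(h(u,u'),y_1,\dots,y_k)=\sum\alpha_{v,v'}\,h\bigl(\rho(v)u,\rho(\tau v')u'\bigr).
\]
This is clear for $q=y_0$. Suppose that it holds for $q$, and let $b$ be a Jordan monomial in $y_1,\dots,y_k$. Then $\rho(b)=\rho(\pi b)$ by (P3), and $\pi b$ is fixed by $\tau$. So (P4) gives the formula for $b\cdot q$, and the claim follows by induction. If $\pi(q)=0$, the right-hand side vanishes.

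(2) Write $u=u_++u_-$ with $u_+=eu(1-e)$ and $u_-=(1-e)ue$, and similarly for $u'$. Then
\[
\rho(v)u=vu_++u_-\tau(v),\qquad 2h(u,u')=u_+u'_-+u'_+u_-.
\]
The first term on the right of the required identity is thus $\frac12\bigl(vu_+u'_-v'+\tau(v')u'_+u_-\tau(v)\bigr)$. The second is obtained by exchanging $u$ and $u'$. Their sum is the left-hand side.
\end{proof}

\subsection{Paths}

The next polynomial can be cut at many different places. For $l\geq2$ put
\[
P_l=(\cdots((w_1\cdot w_2)\cdot w_3)\cdots)\cdot w_l,
\]
and define $\phi_l\in\Lambda^{\otimes l}$, with variables $s_i,t_i$ in the $i$-th factor, by
\[
\phi_l=\prod_{i}(s_i-t_i)^2\ \prod_{i<l}(s_i+t_i-s_{i+1}-t_{i+1})\prod_{j\geq i+2}(s_i-s_j)(s_i-t_j)(t_i-s_j)(t_i-t_j).
\]

\begin{lemma}
\label{lem::path}
Let $B$ be a finite-dimensional unital Jordan algebra, decomposed with respect to $x\in B$. Suppose that each of $w_1,\dots,w_l,y_1,\dots,y_k$ lies in a Peirce space, that $\phi_l$ does not vanish at the labels of the $w_i$, and that $l\geq2k+2$. Then either $P_l=0$ in $B$, or there is an idempotent $e\in\kk[x]$ such that
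\[
y_1,\dots,y_k\in B_1,\qquad P_l=h(u,u'),\qquad u,u'\in B_{1/2}.
\]
Here $u$ is a multilinear Jordan monomial in $w_1,\dots,w_j$, and $u'$ is one in $w_{j+1},\dots,w_l$, for some $0<j<l$.
\end{lemma}
\begin{proof}
Assume that $P_l\neq0$. We show by induction that there are distinct scalars $c_0,\dots,c_l$ with $w_i\in B_{c_{i-1}c_i}$ and $P_i\in B_{c_0c_i}$.

Each $w_i$ has two different labels. The pairs of labels of $w_1$ and $w_2$ meet by (P1), and they are different since their sums are different. This gives $c_0,c_1,c_2$. For $i\geq2$, the labels of $w_{i+1}$ avoid those of $w_1,\dots,w_{i-1}$, which are $c_0,\dots,c_{i-1}$. Since $P_i\cdot w_{i+1}\neq0$, one of them is $c_i$. The other is new, and we call it $c_{i+1}$.

The $y_i$ have at most $2k$ labels in total, and $l-1>2k$. Choose $0<j<l$ such that $c_j$ is not one of them, and put $e=1-e_{c_j}$. By (P2), $P_l=u\cdot u'$, where
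\[
u=(\cdots(w_1\cdot w_2)\cdots)\cdot w_j\in B_{c_0c_j},\qquad u'=(\cdots(w_{j+1}\cdot w_{j+2})\cdots)\cdot w_l\in B_{c_jc_l}.
\]
These two spaces lie in $B_{1/2}$, while the $y_i$ and $P_l\in B_{c_0c_l}$ lie in $B_1$.
\end{proof}

\section{Localizing at the spectrum of a variable}
\label{sec::local}

\subsection{Multilinear components as modules}

Let $Y=\{y_1,\dots,y_k\}$ be nonempty, and let $x$ be one more variable. Denote by
\[
M_Y\subset\JJ\langle x,Y\rangle,\qquad N_Y\subset\AAA\langle x,Y\rangle
\]
the subspaces of elements that are multilinear in $Y$ and of arbitrary degree in $x$. The polynomial ring $\Lambda_Y=\Lambda^{\otimes k}$ acts on both: an element $\lambda$ of the $i$-th factor acts by the substitution $y_i\mapsto\lambda y_i$. The map $\pi\colon M_Y\to N_Y$ is $\Lambda_Y$-linear.

Encode the monomial $x^{n_0}y_{\sigma(1)}x^{n_1}\cdots y_{\sigma(k)}x^{n_k}$ by $\sigma$ and $\xi_0^{n_0}\cdots\xi_k^{n_k}$. This gives
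\begin{equation}
\label{eq::NY}
N_Y=\bigoplus_{\sigma}\kk[\xi_0,\dots,\xi_k].
\end{equation}
On the summand $\sigma$, the factor of $\Lambda_Y$ attached to $y_{\sigma(j)}$ acts through $\{s,t\}=\{\xi_{j-1},\xi_j\}$.

\begin{lemma}
\label{lem::fg}
The $\Lambda_Y$-modules $N_Y$ and $M_Y$ are finitely generated.
\end{lemma}
\begin{proof}
In~\eqref{eq::NY} each $\xi_j$ satisfies a monic quadratic equation over $\Lambda_Y$. This settles the case of $N_Y$. For $k\leq2$, the module $M_Y$ embeds into $N_Y$ by (F1), and $\Lambda_Y$ is Noetherian. Let $q_1,\dots,q_r$ generate $M_{\{a,b\}}$.

For $k>2$, consider in a monomial of $M_Y$ the last product in which both factors involve $Y$. This shows that the monomial is obtained from an element of $M_{\{a,b\}}$ by substituting $a\in M_{Y'}$ and $b\in M_{Y''}$, for some partition $Y=Y'\sqcup Y''$ into nonempty subsets. The spaces $M_{Y'}$ and $M_{Y''}$ are stable under the operators $L_x$ and $L_{x\cdot x}$. Hence
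\[
M_Y=\sum_{Y',Y'',j}q_j(M_{Y'},M_{Y''}).
\]
Each summand is a quotient of $M_{Y'}\otimes M_{Y''}$, and we conclude by induction.
\end{proof}

\subsection{Testing in finite-dimensional algebras}

\begin{definition}
Let $\phi\in\Lambda_Y$. A \emph{$\phi$-test} is a substitution of $x$ and $Y$ into a finite-dimensional unital Jordan algebra, such that each $y_i$ lies in a Peirce space of $x$ and $\phi$ does not vanish at the labels of these spaces. The test is \emph{associative} if the algebra is an associative algebra with its Jordan product.
\end{definition}

\begin{lemma}
\label{lem::test}
\begin{enumerate}
\item If $\mu\in M_Y$ vanishes in every $\phi$-test, then $\phi^N\mu=0$ for all large $N$.
\item Let $\nu\in N_Y$. Suppose that in each associative $\phi$-test the value of $\nu$ equals the value of some element of $M_Y$, which may depend on the test. Then $\phi^N\nu\in\pi(M_Y)$ for all large $N$.
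\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fm\subset\Lambda_Y$ be a maximal ideal with $\phi\notin\fm$, given by maximal ideals $\fm_1,\dots,\fm_k$ of $\Lambda$. Fix $n\geq1$.

(1) Adjoin a unit to $\JJ\langle x,Y\rangle$. Divide by the ideal generated by the spaces $\fm_i^ny_i$ and by all monomials of degree at least two in some $y_i$. The quotient is $\kk[x]\oplus B_+$, where
\[
B_+=\bigoplus_{\emptyset\neq Y'\subset Y}M_{Y'}\Big/\sum_{y_i\in Y'}\fm_i^nM_{Y'}.
\]
By Lemma~\ref{lem::fg}, $B_+$ is finite-dimensional. So the action of $\Lambda$ on $B_+$ defined by multiplication with $x$ kills an ideal $\mathfrak a$ of finite codimension.

Choose a nonzero polynomial $q$ with $q(s),q(t)\in\mathfrak a\,\kk[s,t]$. Averaging over the exchange of $s$ and $t$ shows that $\mathfrak a\,\kk[s,t]\cap\Lambda=\mathfrak a$. By~\eqref{eq::Lq}, the space $q(x)\kk[x]$ therefore annihilates $B_+$, and so it is an ideal. The quotient $\kk[x]/(q)\oplus B_+$ is a finite-dimensional algebra in which $y_i$ is a generalized eigenvector at $\fm_i$. It is thus a $\phi$-test, and we obtain $\mu\in\sum_i\fm_i^nM_Y\subset\fm^nM_Y$.

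This holds for all $n$. By Krull's intersection theorem, $\mu$ vanishes in the localization at $\fm$. Hence every maximal ideal containing the annihilator of $\mu$ contains $\phi$, and the Nullstellensatz finishes the proof.

(2) Take the quotient of $\AAA\langle x,Y\rangle$ by the ideal with the same generators. It is $\kk[x]\oplus B_+$, with $N_{Y'}$ in place of $M_{Y'}$. Divide by a polynomial in $x$ that kills $B_+$ on both sides. This is an associative $\phi$-test, and it gives $\nu\in\pi(M_Y)+\fm^nN_Y$. Now argue as before in the finitely generated module $N_Y/\pi(M_Y)$.
\end{proof}

\subsection{Removing finitely many obstructions}

\begin{proposition}
\label{prp::key}
Let $\kk$ be any field of characteristic zero, and let $k\geq0$. Let $\Sigma$ be a finite set of multilinear special identities $q(y_0,y_1,\dots,y_j)$ with $j\leq k$. There is a multilinear Jordan polynomial $f$ in new variables such that:
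\begin{enumerate}
\item $\pi(f)\neq0$;
\item $q(f,y_1,\dots,y_j)=0$ in the free Jordan algebra, for all $q\in\Sigma$;
\item $\{y_1\cdots y_i\,\pi(f)\,y_{i+1}\cdots y_j\}$ lies in the image of $\pi$, for all $0\leq i\leq j\leq k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $l=2k+2$ and $f_N=\phi_l^NP_l\in M_{\{w_1,\dots,w_l\}}$. We show that $f_N$ has properties (1)--(3) for large $N$. They can be checked after extension of scalars, so we assume that $\kk$ is algebraically closed.

The word $w_1\cdots w_l$ occurs in $\pi(P_l)$ with coefficient $2^{1-l}$. On the corresponding summand of~\eqref{eq::NY}, $\phi_l$ acts through $\{s_i,t_i\}=\{\xi_{i-1},\xi_i\}$. None of its factors vanishes under this substitution, which proves (1).

For (2) and (3), take $Y=\{w_1,\dots,w_l,y_1,\dots,y_j\}$ and regard $\phi_l$ as an element of $\Lambda_Y$. Consider a $\phi_l$-test. By Lemma~\ref{lem::path}, either $P_l$ vanishes in it, or $P_l=h(u,u')$ for an idempotent $e\in\kk[x]$ with all $y_i\in B_1$.

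In both cases $q(P_l,y_1,\dots,y_j)$ vanishes, by Lemma~\ref{lem::cut}(1). If the test is associative, Lemma~\ref{lem::cut}(2) shows that the value of $\{y_1\cdots y_i\,\pi(P_l)\,y_{i+1}\cdots y_j\}$ is the value of an element of $M_Y$. Indeed, $\rho(y_i)=2L_{y_i}$, and the projection onto $B_1$ is the operator $2L_e^2-L_e$. The element $\phi_l$ acts only on the variables $w_i$, so Lemma~\ref{lem::test} gives (2) and (3) for $f_N$.

Finally, $f_N$ is homogeneous in $x$. Let $f$ be its complete linearization. In characteristic zero this preserves all three properties.
\end{proof}

\section{Recognizing the $\ZZ_2$-invariants inside the free Jordan algebra}
\label{sec::proof}

We now prove Theorem~\ref{thm::main} by constructing a lift of $w\mapsto\{w\}$ to $J$ on an ideal of $A$. Put $m=2D+4$. Proposition~\ref{prp::key} is used twice: first to define the lift on tensors of length at most $m$, and then to make it respect the relations of \S\ref{sec::model}.

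\subsection{Lifting one factor}

Apply Proposition~\ref{prp::key} with $k=2m$ and $\Sigma=\emptyset$. We obtain a multilinear polynomial $f(\bz)$, $\bz=(z_0,\dots,z_r)$, with $\pi(f)\neq0$. We also obtain multilinear Jordan polynomials $F_{i,j}$, for $0\leq i,j\leq m$, such that
\[
\pi F_{i,j}(\bz;a_1,\dots,a_i;b_1,\dots,b_j)=\{a_1\cdots a_i\,\pi f(\bz)\,b_1\cdots b_j\}.
\]
We choose $F_{0,1}=2f(\bz)\cdot b_1$.

For tensors $u,v$ of Jordan elements, of length at most $m$, we write $F(\bz;u;v)$ for the bilinear extension of the $F_{i,j}$. We write $u^{\op}$ for the reversed tensor. Consider the following equations, in which $u,u',v,w$ are tensors of distinct variables:
\begin{align}
F(\bz;u\otimes r\otimes u';v)&=0=F(\bz;v;u\otimes r\otimes u'),\label{eq::a}\\
F(\bz;u;v)&=F(\bz;v^{\op};u^{\op}),\label{eq::b}\\
2\,c\cdot F(\bz;u;v)&=F(\bz;c\otimes u;v)+F(\bz;u;v\otimes c),\label{eq::c}\\
F(\bz;u;v\otimes f(\bz')\otimes w)&=F(\bz';u\otimes f(\bz)\otimes v;w).\label{eq::d}
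\end{align}
Here $r$ is one of the two expressions~\eqref{eq::relations}, and we allow all lengths for which the arguments of $F$ have length at most $m$.

This is a finite list. Each equation is multilinear, contains the variable $z_0$, and becomes true after applying $\pi$. So the differences of the two sides form a finite set $\Sigma$ of multilinear special identities. Apply Proposition~\ref{prp::key} to $\Sigma$, with $z_0$ in the role of $y_0$. We obtain a multilinear polynomial $f'$ with $\pi(f')\neq0$, such that \eqref{eq::a}--\eqref{eq::d} hold identically once $f'$ is substituted for $z_0$.

Call a tuple $\bz$ of elements of $J$ \emph{admissible} if $z_0$ is a value of $f'$. For such a tuple put $g_{\bz}=\pi f(\bz)\in H$.

\begin{lemma}
\label{lem::Phi}
For admissible $\bz$ there are bilinear maps $\Phi_{\bz}\colon A\times A\to J$ such that, for all $u,v,w\in A$, all $c\in J$ and all admissible $\bz'$:
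\begin{enumerate}
\item $\pi\Phi_{\bz}(u,v)=\{u\,g_{\bz}\,v\}$, and $\Phi_{\bz}(1,\pi c)=2f(\bz)\cdot c$;
\item $\Phi_{\bz}(u,v)=\Phi_{\bz}(\tau v,\tau u)$;
\item $2\,c\cdot\Phi_{\bz}(u,v)=\Phi_{\bz}(\pi(c)u,v)+\Phi_{\bz}(u,v\pi(c))$;
\item $\Phi_{\bz}(u,v\,g_{\bz'}\,w)=\Phi_{\bz'}(u\,g_{\bz}\,v,w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq::a}, the map $F(\bz;-;-)\colon T_m\times T_m\to J$ vanishes when either argument lies in $R_m$. By Proposition~\ref{prp::model}, it descends to a map $\Phi_{\bz}$ on $A\times A$. Property (1) holds by construction. To check the others, represent $u,v,w$ by elements of $T_{D+1}$, using Lemma~\ref{lem::span}. Since $2(D+1)+1\leq m$, equations \eqref{eq::b}--\eqref{eq::d} apply and give (2)--(4).
\end{proof}

\subsection{Lifting two factors}

The element $\Phi_{\bz}(u,v)$ may depend on more than the product $u\,g_{\bz}\,v$. This ambiguity disappears when two factors $g_{\bz}$ are present. The passage from an ideal to its square is the one used for quasi-free algebras by Cuntz and Quillen (\cite{CQ}).

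Let $\calG\subset A$ be the ideal generated by the $g_{\bz}$ for all admissible $\bz$. It is stable under $\tau$.

\begin{proposition}
\label{prp::Psi}
There is a linear map $\Psi\colon\calG^2\to J$ with $\Psi(u\,g_{\bz}\,v\,g_{\bz'}\,w)=\Phi_{\bz}(u,v\,g_{\bz'}\,w)$. For $\omega\in\calG^2$ and $c\in J$ it satisfies
\[
\pi\Psi(\omega)=\{\omega\},\qquad \Psi(\tau\omega)=\Psi(\omega),\qquad 2\,c\cdot\Psi(\omega)=\Psi\bigl(\pi(c)\omega+\omega\pi(c)\bigr).
\]
\end{proposition}
\begin{proof}
Let $\alpha=\sum_iu_i\,g_{\bz_i}v_i$ and $\beta=\sum_ju'_j\,g_{\bz'_j}v'_j$ be elements of $\calG$. By Lemma~\ref{lem::Phi}(4),
\[
\sum_i\Phi_{\bz_i}(u_i,v_i\beta)=\sum_j\Phi_{\bz'_j}(\alpha u'_j,v'_j).
\]
The left side does not depend on the expression chosen for $\beta$, and the right side does not depend on the expression chosen for $\alpha$. We obtain a bilinear map $\calG\times\calG\to J$. The left side shows that it takes the same value on $(\alpha a,\beta)$ and on $(\alpha,a\beta)$ for $a\in A$. So it is a linear map on $\calG\otimes_A\calG$.

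Every left ideal of a free associative algebra is a free module (\cite{Cohn_rings}). Hence $\calG$ is flat, and the multiplication map $\calG\otimes_A\calG\to\calG^2$ is an isomorphism. This defines $\Psi$.

The first and third identities follow from Lemma~\ref{lem::Phi}(1) and (3). For the second, let $\omega=u\,g_{\bz}\,v\,g_{\bz'}\,w$. Properties (2) and (4) give
\[
\Psi(\tau\omega)=\Phi_{\bz'}\bigl(\tau w,\tau(u\,g_{\bz}\,v)\bigr)=\Phi_{\bz'}(u\,g_{\bz}\,v,w)=\Psi(\omega).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::main}]
By Proposition~\ref{prp::Psi}, the image of $\Psi$ is an ideal of $J$. It meets $S$ trivially. Indeed, if $\pi\Psi(\omega)=0$, then $\tau\omega=-\omega$. So $\Psi(\omega)=\Psi(\tau\omega)=-\Psi(\omega)$, and $\Psi(\omega)=0$. Moreover, each $\omega\in H\cap\calG^2$ equals $\frac12\pi\Psi(\omega)$, so $H\cap\calG^2\subset\pi(J)$.

Let $g=f(f',z_1,\dots,z_r)$, and let $p$ be the Jordan product of two copies of $g$ in disjoint sets of variables. Substituting one nonzero multilinear associative polynomial into another, in disjoint variables, gives a nonzero polynomial. Hence $\pi(p)\neq0$.

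Every value of $p$ on $J$ has the form
\[
f(\bz)\cdot f(\bz')=\tfrac12\Psi(g_{\bz}\,g_{\bz'})
\]
with $\bz$ and $\bz'$ admissible, and its image under $\pi$ lies in $\calG^2$. Therefore $I\subset\Psi(\calG^2)$ and $\calI\subset\calG^2$. Both assertions of the theorem follow.
\end{proof}

\section{Around the Jordan operad}
\label{sec::around}

\subsection{Dependence on the number of generators}

Our polynomial $p$ depends on $D$. This cannot be avoided.

\begin{proposition}
If a multilinear polynomial $p$ of degree $k$ has the properties stated in Theorem~\ref{thm::main} for $D$ generators, then $D\leq3k+1$.
\end{proposition}
\begin{proof}
Suppose that $D\geq3k+2$. Choose $n\in\{2k,2k+2\}$ divisible by $4$. The element
\[
\omega=\{x_{k+1}\cdots x_{k+n}\,\pi p(x_1,\dots,x_k)\}
\]
lies in $H\cap\calI$. Let $E$ be the exterior algebra on $\theta_1,\dots,\theta_n$. Evaluate $\omega$ in the ordinary tensor product $\AAA\langle x_1,\dots,x_k\rangle\otimes E$, sending $x_{k+i}$ to $\theta_i$. The result is $2\pi(p)\otimes\theta_1\cdots\theta_n\neq0$.

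The Jordan product of $\theta_i$ with an element of odd degree in the $\theta$'s is zero. By induction, a multilinear Jordan monomial with nonzero value that contains $j\geq1$ of the letters $x_1,\dots,x_k$ contains at most $2j-1$ of the $\theta$'s. Since $n\geq2k$, we get $\omega\notin\pi(J)$, a contradiction.
\end{proof}

\subsection{What remains open}

All our results concern a fixed finite number of generators. We do not decide whether the special identities in infinitely many variables are finitely based. Nor do we decide whether the Jordan operad has asymptotically the same dimensions $n!/2$ as the $\ZZ_2$-invariants of $\Ass$. For fixed $D$ we have found $\dim J_n$ only up to a polynomial error, and we give no explicit value for $c(D)$ or for the degree of $p$. By Theorem~\ref{thm::main}, an exact formula is now a question about the PI-algebras $J/I$ and $J/(I+S)$, since
\[
\dim S_n=\dim(J/I)_n-\dim\bigl(J/(I+S)\bigr)_n,
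\]
and about the quotient $A/\calI$, which has polynomial growth.

\begin{thebibliography}{99}

\bibitem{AP} A.\,A.~Albert, L.\,J.~Paige, \emph{On a homomorphism property of certain Jordan algebras}, Trans. Amer. Math. Soc. 93 (1959).

\bibitem{Berele} A.~Berele, \emph{Homogeneous polynomial identities}, Israel J. Math. 42 (1982).

\bibitem{Bergman} G.\,M.~Bergman, \emph{The diamond lemma for ring theory}, Adv. Math. 29 (1978).

\bibitem{Cohn} P.\,M.~Cohn, \emph{On homomorphic images of special Jordan algebras}, Canad. J. Math. 6 (1954).

\bibitem{Cohn_rings} P.\,M.~Cohn, \emph{Free rings and their relations}, 2nd ed., Academic Press, 1985.

\bibitem{CQ} J.~Cuntz, D.~Quillen, \emph{Algebra extensions and nonsingularity}, J. Amer. Math. Soc. 8 (1995).

\bibitem{DH} V.~Dotsenko, I.\,R.~Hentzel, \emph{On the conjecture of Kashuba and Mathieu about free Jordan algebras}, arXiv preprint (2025).

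\bibitem{Glennie} C.\,M.~Glennie, \emph{Some identities valid in special Jordan algebras but not valid in all Jordan algebras}, Pacific J. Math. 16 (1966).

\bibitem{Jacobson} N.~Jacobson, \emph{Structure and representations of Jordan algebras}, Amer. Math. Soc. Colloq. Publ. 39, 1968.

\bibitem{KM} I.~Kashuba, O.~Mathieu, \emph{On the free Jordan algebras}, Adv. Math. 383 (2021).

\bibitem{KW} A.~Khoroshkin, T.~Willwacher, \emph{Real moduli space of stable rational curves revised}, arXiv preprint (2019).

\bibitem{Macdonald} I.\,G.~Macdonald, \emph{Jordan algebras with three generators}, Proc. London Math. Soc. (3) 10 (1960).

\bibitem{MZ} K.~McCrimmon, E.~Zelmanov, \emph{The structure of strongly prime quadratic Jordan algebras}, Adv. Math. 69 (1988).

\bibitem{Medvedev_nil} Yu.\,A.~Medvedev, \emph{Nil elements of a free Jordan algebra}, Sibirsk. Mat. Zh. 26 (1985).

\bibitem{Medvedev_PI} Yu.\,A.~Medvedev, \emph{Representations of finitely generated Jordan PI-algebras}, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988).

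\bibitem{Shestakov} I.\,P.~Shestakov, \emph{Finitely generated special Jordan and alternative PI-algebras}, Mat. Sb. 122 (1983).

\bibitem{Shirshov} A.\,I.~Shirshov, \emph{On special $J$-rings}, Mat. Sb. 38 (1956).

\bibitem{VZ} A.\,Ya.~Va\u{\i}s, E.\,I.~Zelmanov, \emph{Kemer's theorem for finitely generated Jordan algebras}, Izv. Vyssh. Uchebn. Zaved. Mat. (1989), no.~6.

\bibitem{Zelmanov} E.\,I.~Zelmanov, \emph{On prime Jordan algebras. II}, Sibirsk. Mat. Zh. 24 (1983).

\end{thebibliography}

\end{document}
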